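# The circular law for random matrices with a symmetric variance profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n\times n$ random matrices with independent centered entries whose variances form a symmetric stochastic matrix. Under a logarithmic moment condition, we prove the circular law whenever the largest variance is $O(n^{-\theta})$ for some $\theta>0$. The entries may be discrete, differently distributed and randomly sparsified, and the profile needs no further structure. This covers band matrices in every dimension and random signs on arbitrary regular graphs of polynomial degree. Without symmetry of the variances the statement is known to be false.

## 1. Introduction

For each $n$ let $X_{jk}$, $1\le j,k\le n$, be independent complex random variables with $\mathbf EX_{jk}=0$ and $\mathbf E|X_{jk}|^2=1$. Let $\mathbf S=(S_{jk})$ be a deterministic matrix, the *variance profile*, with
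$$S_{jk}=S_{kj}\ge0,\qquad \sum_kS_{jk}=1. \tag{1.1}$$
Let $\mu_n$ be the empirical eigenvalue distribution of the non-Hermitian matrix $(\sqrt{S_{jk}}X_{jk})$, and let $\mu$ be the uniform distribution on the unit disc.

**Theorem 1.1.** *Assume (1.1), and assume that for some $\eta>0$*
$$\sup_{n,j,k}\mathbf E|X_{jk}|^2\big(\ln(1+|X_{jk}|)\big)^{1+\eta}<\infty. \tag{1.2}$$
*If $\max S_{jk}=O(n^{-\theta})$ for some $\theta>0$, then $\mu_n\to\mu$ weakly in probability.*

This is the case $p_n=1$ of a result for sparse matrices. Let $\varepsilon_{jk}$ be independent Bernoulli variables with mean $p_n$, independent of the $X_{jk}$, and put
$$\mathbf X=\big(\sqrt{S_{jk}/p_n}\;\varepsilon_{jk}X_{jk}\big)_{j,k=1}^n .$$

**Theorem 1.2.** *Assume (1.1) and (1.2). If $\max S_{jk}=O(p_nn^{-\theta})$ for some $\theta>0$, then the empirical eigenvalue distribution of $\mathbf X$ converges to $\mu$ weakly in probability.*

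Götze and A. Tikhomirov [7] proved convergence of the expected distribution for the constant profile $S_{jk}=1/n$, with exponent $19+\eta$ in (1.2). Here $\mathbf S$ may be, for example, the normalized adjacency matrix of any regular graph of degree at least $n^\theta$, with $X_{jk}=\pm1$.

For the constant profile, the work of Girko [6] and Bai [2] led to the theorem of Tao and Vu [20] for i.i.d. entries of finite variance. The sparse i.i.d. case was treated by Wood [24], and for all $np_n\to\infty$ by Rudelson and K. Tikhomirov [16] and by Sah, Sahasrabudhe and Sawhney [18]. Bai and Hu [3] consider Lindeberg's condition. Cook, Hachem, Najim and Renfrew [4] treated doubly stochastic profiles with entries $O(1/n)$.

K. Tikhomirov [21, Problem 9] asked whether every doubly stochastic profile with polynomially small entries gives the circular law. After partial results of Han [11], Han and Song [13] proved this, even for $\max S_{jk}\to0$, under a Dini condition on the entry law which excludes atoms. They also showed that atoms matter: for every $\theta<1/3$ there are doubly stochastic profiles with $\max S_{jk}<n^{-\theta}$ for which a three-point entry law gives the limit $\delta_0$. For laws with atoms and narrow profiles, the positive results known to us use the geometry of one-dimensional bands. These are Han's theorems for periodic block bands of width $\gg\ln n$ [12] and for periodic strips of polynomial width (see the account in [13]).

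**Remark 1.3.** Theorem 1.1 answers K. Tikhomirov's question affirmatively for all symmetric profiles and all laws satisfying (1.2). By the example in [13], symmetry cannot be replaced by double stochasticity. We do not decide the case of nonsymmetric profiles with $\theta\ge1/3$. We also do not reach subpolynomial sparsity or remove the logarithm from (1.2), so the sharpest results for the constant profile are not contained in ours.

We outline the proof. The task is to bound $\ln|\det(\mathbf X-z\mathbf I)|$ from below. We cover almost all indices by pairs of sets $I_g,J_g$ on which the profile contains an expander (Section 3). Along a matching in each of the blocks $I_g\times J_g$ and $J_g\times I_g$ we add a tiny continuous perturbation. Section 4 shows that removing the perturbation from a block changes its determinant little, whatever deterministic matrix is added to the block. Section 5 estimates the determinant of the perturbed matrix, and Section 6 removes the perturbations one pair at a time. No bound on the smallest singular value of $\mathbf X-z\mathbf I$ itself is needed.

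Several ideas are borrowed. The treatment of spread null vectors follows Rudelson and Vershynin [17]. The comparison of a row with a much sparser one goes back to Halász [10] and to Kahn, Komlós and Szemerédi [14]. Comparing a determinant with its second moment, a permanent, is the method of [5] and [13]; the latter also uses the bound of Gurvits [9]. Section 3 uses extremal subgraphs in the manner of [15], and a container argument of Kleitman–Winston type. Lemma A.1 is a variant of an inequality of Anari and Oveis Gharan [1].

**Notation.** We write $L=\ln n$ and take $n$ large. The letter $C$ denotes constants independent of $n$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_2$, and $s_1\ge s_2\ge\cdots$ are singular values. For a matrix $\mathbf M$, the principal submatrix on $V$ is $\mathbf M_V$, and $\mathbf M^{I,J}$ is obtained by deleting the rows $I$ and the columns $J$. Sums of entries are written $P(A,B)=\sum_{j\in A,k\in B}P_{jk}$. Decreasing $\theta$, we assume $\theta\le1$ and $S_{jk}\le p_nn^{-\theta}$. We fix
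$$\delta=\frac\theta{40},\quad c=\frac\theta{10},\quad \alpha=\frac{\delta^2}{50},\quad \beta=\frac{c\alpha}{1000},\quad \gamma=\frac{\beta\delta}{100}.$$

## 2. Convergence of the singular values and truncation

Put $\mathbf M=\mathbf X-z\mathbf I$ and $U(z)=\int\ln|z-\zeta|\,\mu(d\zeta)$. Thus $U(z)=(|z|^2-1)/2$ for $|z|\le1$ and $U(z)=\ln|z|$ otherwise. Let $\nu(\cdot,z)$ be the limiting spectral distribution of $\mathbf M\mathbf M^*$ for the constant profile. It has compact support and $\int\ln x\,\nu(dx,z)=2U(z)$; see [2, 7]. Hence
$$\Delta(\tau,z):=\int\ln(\tau^2+x)\,\nu(dx,z)-2U(z)\downarrow0\qquad(\tau\downarrow0).$$

**Lemma 2.1.** *For fixed $z$ and $\tau>0$, $\frac1n\ln\det(\tau^2\mathbf I+\mathbf M\mathbf M^*)\to2U(z)+\Delta(\tau,z)$ in probability.*

*Proof.* Truncate the $X_{jk}$ at $n^{\theta/8}$ and recenter them. This changes $\mathbf X$ by $o(\sqrt n)$ in Frobenius norm, and hence the left side by $o(1)$, in probability. The new entries are bounded by $n^{-\theta/3}$ and have variances $(1+o(1))S_{jk}$.

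Expand the expected normalized trace of a word in $\mathbf X,\mathbf X^*$ over closed walks. Walks whose graph has a cycle, or which use an entry more than twice, contribute $O(n^{-\theta/3})$. Each shape of doubly traversed tree contributes $1+o(1)$, by summation over its leaves. The same count shows that the variance tends to zero. So the moments of $\mathbf M\mathbf M^*$ have the same limits as for the constant profile. ∎

Let $\mathcal E_{jk}=\{\varepsilon_{jk}|X_{jk}|>n^{\theta/8}\}$, and let $\mathcal F$ be generated by the variables $X_{jk}I_{\mathcal E_{jk}}$. Write
$$\mathbf X=\mathbf A+\mathbf Y,\qquad \mathbf A=\mathbf E(\mathbf X\mid\mathcal F).$$
Put $S^\circ_{jk}=0$ if $j=k$, if $S_{jk}<n^{-2}$, or if $\mathcal E_{jk}\cup\mathcal E_{kj}$ occurs. Put $S^\circ_{jk}=S_{jk}$ otherwise. By (1.2) and Markov's inequality, the event
$$\Omega_n=\Big\{\|\mathbf A\|_2^2\le nL^{-1-\eta/2},\ \ \sum_{j,k}(S_{jk}-S^\circ_{jk})\le n^{1-\theta/5}\Big\}\in\mathcal F$$
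has probability $1-o(1)$. **Until the end of Section 5 we condition on $\mathcal F$ and assume $\Omega_n$.**

The entries $y_{jk}$ of $\mathbf Y$ are then independent, centered and bounded by $n^{-\theta/3}$. Their variances are at most $2S_{jk}$ and at least $(1-o(1))S_{jk}^\circ$. For an independent copy $y'_{jk}$ it follows that
$$\lambda_{jk}:=\Pr\{|y_{jk}-y_{jk}'|\ge1/n\}\ge n^{\theta/2}S^\circ_{jk}. \tag{2.1}$$

Suppose that $\det\mathbf H^{I,J}\ne0$. We call $(j,k)\in I\times J$ a *pivot* if restoring row $j$ and column $k$ multiplies the modulus of this minor by at least $1/(2n)$.

**Lemma 2.2.** *Let $\mathbf H$ be a square matrix with independent entries, and define $\lambda_{jk}$ from its entries as in (2.1). Fix $I,J$ of equal size and $F\subset I\times J$. The probability that $\det\mathbf H^{I,J}\neq0$ and $F$ contains no pivot is at most $\exp(-\frac12\sum_F\lambda_{jk})$.*

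*Proof.* Condition on the entries outside $I\times J$. The factor in question is $|H_{jk}-u_{jk}|$ with $u_{jk}$ fixed, and $\Pr\{|H_{jk}-u_{jk}|<1/(2n)\}^2\le1-\lambda_{jk}$. ∎

## 3. Properties of the variance profile

**Definition 3.1.** An $m\times m$ matrix $\mathbf P$, $m\le n$, with entries in $[0,n^{-c}]$ is *expanding* if

- (E1) its row and column sums lie in $[1-n^{-c},1+n^{-c}]$;
- (E2) $\|\mathbf P-m^{-1}\mathbf 1\mathbf 1^T\|\le1-\alpha$;
- (E3) $P(A,B)\le n^{-\gamma}\max(|A|,|B|)$ whenever $|A|,|B|\le n^{-\beta}m$.

In that case $m\ge n^c/2$, and $\mathbf P^T$ is expanding too.

**Proposition 3.2.** *There are disjoint sets $I_1,J_1,\dots,I_N,J_N$ with $|I_g|=|J_g|=m_g$ which cover all but $n^{1-\delta/2}$ indices, such that each $I_g\times J_g$ carries an expanding matrix with entries $P_{jk}\le n^{\theta/4}S^\circ_{jk}$.*

*Proof.* **Step 1: decomposition of the edges.** Regard $\mathbf S^\circ$ as a weighted undirected graph. While the remaining edges have total weight at least $n^{1-\delta}$, take a bipartite subgraph with at least half of this weight. Choose in it an induced subgraph $\Gamma$ maximizing $e^{1-\delta}/v$, where $e$ is its weight and $v$ its number of vertices. Remove the edges of $\Gamma$ and repeat.

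We have $e^{1-\delta}/v\ge n^{-2\delta}/2$. Together with $e\le v^2n^{-\theta}$ this gives $e\ge n^{\theta/2}$. Comparison with $\Gamma$ minus one vertex shows that the weighted degrees satisfy $d_j\ge e/v\ge n^{-2\delta}/2$.

For a vertex set $A$ of $\Gamma$ let $\operatorname{vol}A=\sum_Ad_j$, and let $xe$ and $ye$ be the weights inside $A$ and inside its complement. Maximality gives $x^{1-\delta}+y^{1-\delta}\le1$, so $x^{1-\delta}\le1-y$. If $\operatorname{vol}A\le e$, then $x\le1/2$, and we obtain
$$xe\le\operatorname{vol}A\cdot(\operatorname{vol}A/e)^\delta,\qquad(1-x-y)e\ge\tfrac\delta4\operatorname{vol}A. \tag{3.1}$$
Let $\mathbf T=(\Gamma_{jk}/\sqrt{d_jd_k})$, with rows and columns indexed by the two sides of $\Gamma$. Then $\|\mathbf T\|=1$, and Cheeger's inequality gives $s_2(\mathbf T)\le1-\delta^2/32$.

**Step 2: sampling of the vertices.** Assign the indices independently, each to at most one subgraph, so that $j$ goes to $\Gamma$ with probability $d_j$. The expected number of unassigned indices is $O(n^{1-\delta})$.

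Fix $\Gamma$, and let $\chi_j$ indicate assignment to it. Multiply row $j$ of $\mathbf T$ by $\chi_j/\sqrt{d_j}$ to get $\mathbf T_1$. Multiply column $k$ of $\mathbf T_1$ by $\chi_k/\sqrt{d_k}$ to get $\mathbf T_2$. Put $\omega=n^{-\theta/5}$. With probability $1-e^{-L^2/C}$, each side receives $e\pm\sqrt eL$ indices, and
$$\Big|\sum_k\frac{\chi_k\Gamma_{jk}}{d_jd_k}-1\Big|\le\omega\ \text{ for all vertices }j,\quad\|\mathbf T_1^*\mathbf T_1-\mathbf T^*\mathbf T\|\le\omega,\quad\|\mathbf T_2\mathbf T_2^*-\mathbf T_1\mathbf T_1^*\|\le\omega. \tag{3.2}$$
Indeed, each of these is a sum of independent centered terms of norm at most $n^{-\theta/2}$, with variance $O(n^{-\theta/2})$; for the last one, condition on $\mathbf T_1$. So the scalar and matrix Bernstein inequalities [22] apply.

Fix an assignment for which this holds for all $\Gamma$ and $O(n^{1-\delta})$ indices are unassigned. Equalize the two sides of each $\Gamma$ by discarding a random subset of the larger one. With positive probability this changes each sum by at most $\omega$. Let $\mathbf P$ be the resulting square submatrix of $\mathbf T_2$. It satisfies (E1) and the required bound on the entries, and $s_2(\mathbf P)\le1-\delta^2/40$. By (E1) its top singular vectors are within $o(1)$ of the constant unit vector. This gives (E2).

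**Step 3: proof of (E3).** Put $x=\sqrt2\,n^{-\beta/2}$. For a set $B$ of columns of $\mathbf T$ with $\operatorname{vol}B\le xe$, let $f_B=(\sqrt{d_k}I_{\{k\in B\}})$ and $h_j=\Gamma(j,B)/d_j\le1$. The rows with $h_j>x^{\delta/4}$ have volume at most $x^{-\delta/4}\operatorname{vol}B$. Applying (3.1) to their union with $B$ gives
$$\|\mathbf Tf_B\|^2=\sum d_jh_j^2\le5x^{\delta/4}\operatorname{vol}B.$$
By (3.2), $\|\mathbf T_1f_B\|^2\le6x^{\delta/4}\operatorname{vol}B$.

Now let $A$ be a set of at most $x^2e$ rows of $\mathbf P$, and put $g_k=(\mathbf T_1^*\mathbf 1_A)_k/\sqrt{d_k}$. Then $g_k\le2$ and $\sum d_kg_k=|A|$. The set $B=\{k:g_k>x^{\delta/16}\}$ has volume at most $x^{-\delta/16}|A|\le xe$. Hence
$$\|\mathbf T_1^*\mathbf 1_A\|^2\le x^{\delta/16}|A|+2\langle\mathbf 1_A,\mathbf T_1f_B\rangle\le7x^{\delta/16}|A|.$$
By (3.2), $\|\mathbf P^T\mathbf 1_A\|^2\le8x^{\delta/16}|A|$. The Cauchy–Schwarz inequality gives (E3). ∎

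In the rest of this section $\mathbf P$ is expanding.

**Lemma 3.3.** *If $B$ is a set of $s$ columns, then $\|\mathbf P\mathbf 1_B\|^2\le s\big(1-\alpha(1-s/m)+o(1)\big)$. If $n^{-2\beta}m\le s\le(1-\epsilon)m$ with $\epsilon>0$ fixed, then at least $s+\frac\alpha2s(1-s/m)$ rows satisfy $P(j,B)\ge n^{-c/10}$.*

*Proof.* For the first claim, split $\mathbf 1_B$ into its constant and mean-zero parts and use (E1) and (E2). In the second claim, the rows in question carry weight $(1-o(1))s$, so the Cauchy–Schwarz inequality applies. ∎

Put $k_0=\lfloor n^{-3\beta}m\rfloor$ and $K=\lceil L^{11}\rceil$. A pair $(I,J)$ of row and column sets of equal size is called *matchable* if
$$|A|+|B|\le|I|+k_0/2\quad\text{for all }A\subset I,\ B\subset J\text{ with }P(A,B)\le mn^{-c/10}.$$

**Lemma 3.4.** *(a) Every pair with $|I|=|J|\ge m-Kk_0$ is matchable.*

*(b) There is a matching $\Pi$ between rows and columns, with at least $(1-2n^{-c/100})m$ edges, such that the endpoints of every subset of $\Pi$ form a matchable pair.*

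*Proof.* (a) Let $|A|+|B|>|I|+k_0/2$, and assume by symmetry that $|B|\le|A|$. Then $|B|>k_0/2$, and the set $A^c$ of all other rows has at most $|B|+Kk_0$ elements. We claim that $P(A^c,B)\le(1-\alpha/10)|B|$. This follows from (E3) if $|B|\le n^{-2\beta}m$, and from Lemma 3.3 if $n^{-2\beta}m<|B|\le0.6m$. Otherwise it follows from $|A^c|\le0.4m$. Hence $P(A,B)\ge\alpha k_0/40>mn^{-c/10}$.

(b) Put $\omega=n^{-c/100}$, and suppose $P(A,B)\le\omega^{10}m$. Random sampling gives $B_0\subset B$ with $|B_0|\le2mn^{-c/2}$ and $|n^{c/2}P(j,B_0)-P(j,B)|\le\omega^8$ for all $j$. Define
$$A^+=\{j:n^{c/2}P(j,B_0)\le2\omega^8\},\qquad B^+=\{k:P(A^+,k)\le\omega^6\}.$$
Then $|A\setminus A^+|\le\omega^2m$, $|B\setminus B^+|\le3\omega^2m$ and $P(A^+,B^+)\le\omega^6m$. The pair $(A^+,B^+)$ depends only on $B_0$, so at most $\exp(3mn^{-c/2}L)$ such pairs occur.

Take a random bipartite graph with independent edges of probabilities $\omega^{-4}P_{jk}$. With positive probability all its degrees are $\omega^{-4}(1\pm\omega)$, and every $A^+\times B^+$ contains at most $3\omega^2m$ of its edges. By König's edge-coloring theorem it contains a matching $\Pi$ of the required size. At most $7\omega^2m\le k_0/2$ edges of $\Pi$ lie in any $A\times B$ as above. Finally, if $(I,J)$ are the endpoints of a subset of $\Pi$ and $A\subset I$, $B\subset J$, then at least $|A|+|B|-|I|$ edges of $\Pi$ lie in $A\times B$. ∎

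## 4. The smallest singular values of a block

In this section $\mathbf P$ is expanding and $\Pi$ is the matching of Lemma 3.4. Further, $\mathbf Y$ denotes any $m\times m$ matrix with independent entries such that $|y_{jk}|\le1$ and $\lambda_{jk}\ge n^cP_{jk}$.

**Theorem 4.1.** *Let $\mathbf B$ be an arbitrary deterministic matrix and $\mathbf H=\mathbf B+\mathbf Y$. With probability at least $1-n^{-10}$ we have $\ln|\det\mathbf H|\ge-4mL$ and*
$$\ln|\det\mathbf H|\ge(1-L^{-4})\ln|\det(\mathbf H+n^{-4}\boldsymbol\Xi)|-m/L$$
*for every $\boldsymbol\Xi$ supported on $\Pi$ with entries of modulus at most one.*

It is essential that no bound on $\|\mathbf B\|$ is assumed.

### Small ball probabilities

Write $u\cdot v=\sum u_lv_l$ and
$$\rho_j(v,t)=\sup_{u\in\mathbb C}\Pr\Big\{\Big|\sum_ly_{jl}v_l-u\Big|\le t\Big\}.$$
Let $\tilde y_{jl}$ have the law of $y_{jl}-y'_{jl}$ conditioned to have modulus at least $1/n$. For a set $E$ of columns, a *$(j,E)$-probe* is a random vector $\ell$ supported on $E$ with independent coordinates. Its coordinate $\ell_l$ is the sum of a Poisson number, with mean $n^\beta P_{jl}$, of independent copies of $\tilde y_{jl}$.

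**Lemma 4.2.** *Suppose that $|v_l|\ge3nt$ for $l\in A$.*

*(a) We have $\rho_j(v,t)\le\exp(-\frac18\min\{1,n^cP(j,A)\})$.*

*(b) If $P(j,A\cap E)\ge n^{-c/10}$ and $\ell$ is a $(j,E)$-probe, then*
$$\rho_j(v,t)\le n^{-c/5}\Pr\{|\ell\cdot v|\le nt\}+e^{-L^2/3}\le n^{-c/10}.$$

*Proof.* (a) The terms of $Z=\sum_lv_l(y_{jl}-y'_{jl})$ are independent and symmetric. Lévy's inequality gives $\Pr\{|Z|>2t\}\ge\frac12(1-e^{-n^cP(j,A)})$, while $\rho_j^2\le\Pr\{|Z|\le2t\}$.

(b) For $\xi\in\mathbb C$ put
$$\psi(\xi)=\sum_{l\in E}n^cP_{jl}\,\mathbf E\big(1-\cos\operatorname{Re}(\xi v_l\tilde y_{jl}/t)\big).$$
The characteristic function of $\sum y_{jl}v_l/t$ has modulus at most $e^{-\psi/2}$. That of $\ell\cdot v/t$ equals $\exp(-n^{\beta-c}\psi)$.

The function $\sqrt\psi$ is even, continuous and subadditive, and the mean of $\psi$ over the unit disc is at least $n^{0.9c}/C$. So for $1\le i\le h:=\lfloor n^{c/4}/(4L)\rfloor$ there are points $\xi_i$ in the disc with $\sqrt{\psi(\xi_i)}=3iL$. The translates $\xi_i+\{\psi\le L^2\}$ are disjoint and lie in $\{\psi\le n^{c/2}\}$.

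Let $G$ be a standard Gaussian vector in $\mathbb R^2=\mathbb C$. Its density at $\xi$ is at most $C$ times the density of $2G$ at $\xi+\xi_i$. Therefore
$$\rho_j(v,t)\le2\mathbf Ee^{-\psi(G)/2}\le\frac Ch\Pr\{\psi(2G)\le n^{c/2}\}+2e^{-L^2/2}.$$
The last probability is at most $3\mathbf E\exp(-n^{\beta-c}\psi(2G))=3\mathbf E\exp(-2|\ell\cdot v|^2/t^2)$. This proves (b). ∎

### Almost null vectors are spread

Fix $1\le k\le k_0$ and put
$$R=R_k=n^{10}\max\{1,s_{Kk}(\mathbf B)\},\qquad T=L^5,\qquad\epsilon=c/2000.$$
The singular value decomposition of $\mathbf B$ gives $\mathbf H=\mathbf B_1+\mathbf H_2$, where $\mathbf B_1$ is deterministic of rank at most $Kk$ and $\|\mathbf H_2\|\le Rn^{-8}$.

Call a unit vector *flat* if at least $k$ of its coordinates have modulus at least $n^{-2}$. Every $k$-dimensional subspace contains a flat vector: choose $k$ coordinates on which a basis has the largest minor, and normalize the vector equal to one on them. Call a unit vector *spread* if all but $\epsilon m/10$ of its coordinates have modulus at least $R^{-T}$.

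**Lemma 4.3.** *Let $\mathcal U$ be a fixed subspace of dimension at most $L^2Kk$. With probability at least $1-\exp(-n^{\gamma/4}k)$, every flat $v$ with $\operatorname{dist}(\mathbf H_2v,\mathcal U)\le R^{-T-2}$ is spread. The same holds for $\mathbf H_2^T$.*

*Proof.* Suppose that $v$ is a counterexample, and let $A_i=\{l:|v_l|\ge R^{-2i}\}$. For some $1\le i\le T/2-1$ we have $|A_{i+1}|\le(1+L^{-2})|A_i|$. Put $A=A_i$, $A'=A_{i+1}$ and $s=|A|$, so that $k\le s\le(1-\epsilon/10)m$. Restricting $R^{2i}v$ to $A'$, we find $(v',u)\in\mathbb C^{A'}\times\mathcal U$ with
$$|v_l'|\ge1\ \ (l\in A),\qquad\|\mathbf H_2v'-u\|\le1/R.$$

Consider the $m$ linear forms $(v',u)\mapsto(\mathbf H_2v'-u)_j$ on $\mathbb C^{A'}\times\mathcal U$. Choose among them a basis of their span with maximal volume, indexed by a set $I_0$. Then $|I_0|\le|A'|+L^2Kk$. By Cramer's rule, every form is a combination of these with coefficients of modulus at most one.

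Now fix $A,A',I_0$ and condition on the rows in $I_0$. Using these rows only, choose a pair $(v',u)$ with $|v_l'|\ge1$ on $A$ on which the forms from $I_0$ have modulus at most $1/R$. On the event described above such a pair exists, and all the other forms have modulus at most $n/R\le n^{-9}$ on it. So the probability for this triple is at most
$$\sup_{v'}\prod_{j\notin I_0}\rho_j(v',n^{-9}). \tag{4.1}$$

Suppose first that $s\le n^{-2\beta}m$. We claim that $\sum_{j\notin I_0}\min\{1,n^cP(j,A)\}\ge n^{\gamma/2}s$. Indeed, if fewer than $n^{\gamma/2}s$ terms equal one, then by (E3) those rows and $I_0$ together carry weight $o(s)$ from $A$. The other terms then sum to at least $n^cs/2$. By Lemma 4.2(a), (4.1) is at most $\exp(-n^{\gamma/2}s/8)$. There are at most $\exp(L^{16}s)$ triples.

Suppose next that $s>n^{-2\beta}m$. Then $|I_0|\le(1+2L^{-2})s$. By Lemmas 3.3 and 4.2(b), (4.1) is at most $\exp(-\frac{c\alpha}{30}s(1-s/m)L)$. There are at most $(em/s)^{4s}$ triples. By the choice of $\beta$, the product of these two numbers is at most $e^{-s}$, and $s\ge n^\beta k$. Summing over $s$ completes the proof. ∎

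**Lemma 4.4.** *For $1\le k\le k_0$ we have $\Pr\{s_{m-k+1}(\mathbf H)\le R_k^{-L^6}\}\le n^{-12}$.*

*Proof.* Put $t_i=R^{2Ti-L^6}$ and suppose that $s_{m-k+1}(\mathbf H)\le t_0$. Apply Lemma 4.3 with $\mathcal U$ the range of $\mathbf B_1$, and likewise to the transpose. Outside a negligible event there are spread vectors $v,w$ with $\|\mathbf Hv\|\le t_0$ and $\|\mathbf H^Tw\|\le t_0$.

**Step 1: vectors with small concentration.** Fix $j$ and consider the event that such $v,w$ exist with $|w_j|\ge R^{-T}$ and $\rho_j(v,t_1)\le n^{-20}$. Condition on the other rows. Choose a unit vector $v'$ which they map to a vector of norm at most $t_0$, and for which $\rho_j(v',t_1)\le n^{-20}$. The existence of $w$ forces $|(\mathbf Hv')_j|\le2R^Tt_0\le t_1$. So the event has probability at most $n^{-20}$, and we exclude it for all $j$.

Let $\rho(v,t)$ be the $\lceil\epsilon m\rceil$-th largest of the numbers $\rho_j(v,t)$. We now have $\rho(v,t_1)\ge n^{-20}$. Hence there are an index $1\le i\le400/c+1$ and a power of two $\rho\ge n^{-21}$ with
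$$\rho(v,t_i)\ge\rho,\qquad\rho(v,t_{i+1})\le2n^{c/20}\rho. \tag{4.2}$$
Fix one of the $O(L)$ pairs $(i,\rho)$. Let $\mathcal E$ be the event that some spread $v$ with $\|\mathbf Hv\|\le t_0$ satisfies (4.2). It suffices to show that $\Pr(\mathcal E)\le n^{-20}$.

**Step 2: adjoining probes.** Put $r=\lceil LKk\rceil$. Independently of $\mathbf H$, draw $\ell_1,\dots,\ell_r$ in turn. Here $\ell_a$ is a $(j,E)$-probe, with $j$ uniformly distributed and $E$ the complement of the earlier supports. Call a probe *proper* if it has at most $3n^\beta$ nonzero coordinates and norm at least $1/n$. If $P(j,E)\ge1/4$, this fails with probability at most $\exp(-n^\beta/10)$.

Fix $\mathbf H\in\mathcal E$ and its vector $v$. As long as the earlier probes are proper, they occupy $o(m)$ columns. So all but $\epsilon m/2$ rows give weight at least $1/4$ to $\{l\in E:|v_l|\ge R^{-T}\}$. By (4.2) and Lemma 4.2(b), the next probe is proper and satisfies $|\ell_a\cdot v|\le nt_i$ with conditional probability at least $n^{c/6}\rho$. In particular we may assume $n^{c/6}\rho\le1$.

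Suppose that all $r$ probes have these two properties. They are then linearly independent, so the space
$$\mathcal W=\{w:\ \mathbf H_2^Tw\in\operatorname{span}(\ell_a),\ \mathbf B_1^Tw=0\}$$
has dimension at least $r-Kk$. Since the supports are disjoint, a unit vector $w\in\mathcal W$ satisfies
$$\mathbf H^Tw=\sum_ac_a\ell_a,\qquad|c_a|\le Rn^{-7}. \tag{4.3}$$
By Lemma 4.3, outside an event of probability $\exp(-n^{\gamma/4}k)$ all flat vectors in $\mathcal W$ are spread.

**Step 3: redundant rows.** Draw $r'=r-2Kk$ independent uniform row indices $j_1,\dots,j_{r'}$. Call $b$ *good* if both of the following hold:

- $\rho_{j_b}(v,t_{i+1})\le2n^{c/20}\rho$;
- some unit $w\in\mathcal W$ vanishes at all $j_{b'}$, $b'\ne b$, and has $|w_{j_b}|\ge R^{-T}$.

The vectors in $\mathcal W$ vanishing at the other indices form a space of dimension at least $k$. This space contains a spread vector, chosen independently of $j_b$. So $b$ is good with probability at least $1-2\epsilon$. With probability at least $1/2$, the set $G$ of good indices has size at least $(1-4\epsilon)r'\ge(1-5\epsilon)r$. Good indices correspond to distinct rows.

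We now bound the probability of this whole configuration from above. Fix the probes, the indices $j_b$ and the set $G$, and condition on all rows other than $j_b$, $b\in G$. Choose a unit vector $v'$ such that $|(\mathbf Hv')_j|\le t_0$ for those other rows, $|\ell_a\cdot v'|\le nt_i$ for all $a$, and $\rho_{j_b}(v',t_{i+1})\le2n^{c/20}\rho$ for $b\in G$. If the configuration occurs, such a vector exists. Multiplying (4.3) by $v'$ then gives
$$|(\mathbf Hv')_{j_b}|\le R^{T+1}t_i\le t_{i+1}\qquad(b\in G).$$
These rows are independent of $v'$ and of each other. Comparing the two estimates, we get
$$\tfrac12\Big(\Pr(\mathcal E)(n^{c/6}\rho)^r-e^{-n^{\gamma/4}k}\Big)\le2^r(2n^{c/20}\rho)^{(1-5\epsilon)r}.$$
Since $\rho\ge n^{-21}$ and $\epsilon=c/2000$, this yields $\Pr(\mathcal E)\le2n^{-cr/20}+n^{21r}e^{-n^{\gamma/4}k}\le n^{-20}$. ∎

### Completion of minors

**Lemma 4.5.** *With probability at least $1-e^{-m}$, for every matchable pair $(I,J)$ there are $I',J'$ with $|I'|=|J'|\le k_0$ and*
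$$|\det\mathbf H^{I',J'}|\ge(2n)^{-|I|}|\det\mathbf H^{I,J}|.$$

*Proof.* We restore rows and columns by pivots, steering their choice with a deterministic potential. Put $\omega=n^{-4\beta}$.

By the max-flow min-cut theorem, there are weights $0\le\psi_{jk}\le n^{c/10}P_{jk}$ on $I\times J$ with row and column sums at most one and total at least $|I|-k_0/2$. Repeatedly discard rows and columns with sum less than $\omega$; this loses at most $2\omega m$. Keep each remaining row and column independently with probability equal to its sum, and divide $\psi_{jk}$ by the product of the two sums. Some outcome gives weights $\psi'\le\omega^{-2}\psi\le n^{-0.8c}$ with all sums $1\pm n^{-c/3}$, on at least $|I|-k_0/2-3\omega m$ rows.

Consider the following auxiliary random greedy matching. Each pair $(j,k)$ is proposed at rate $\psi'_{jk}$, and is accepted if both ends are free. The process stops at an independent exponential time of rate $\omega^3$. Let $\Psi(I_1,J_1)$ be the expected number of accepted pairs when it is run on $I_1\times J_1$.

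*The initial value.* Ignore the stopping, and let $d_j(t)$ be the weight joining a kept vertex $j$ to the vertices free at time $t$. A free vertex $k$ is matched at rate $d_k(t)$. So
$$d_j(t)+\int_0^t\sum_{k\text{ free}}\psi'_{jk}d_k(s)\,ds$$
is a martingale with jumps at most $n^{-0.8c}$ and predictable variation at most $4tn^{-0.8c}$. By Freedman's inequality, with probability $1-1/n$ none of these martingales moves by more than $n^{-c/3}$ before time $\omega^{-2}$. On that interval Gronwall's inequality then gives
$$\max_j\Big|d_j(t)-\frac1{1+t}\Big|\le2n^{-c/3}(1+t)^3\le\frac1{2(1+t)}.$$
So a kept row is free at time $\omega^{-2}$ with probability at most $2\omega$. Hence $\Psi(I,J)\ge|I|-k_0/2-6\omega m$.

*One step.* Deleting a vertex does not increase $\Psi$. Indeed, with the same proposals, the sets of matched or deleted vertices in the two processes always differ in exactly one vertex. Conditioning on the first proposal shows that deleting the ends of a $\psi'$-distributed pair decreases $\Psi$ by at most one on average. Let $F\subset I_1\times J_1$ be the set of pairs for which the decrease is at most $1+\omega$. By Markov's inequality $\psi'(F)\ge\frac\omega2\psi'(I_1,J_1)$. Also $\Psi(I_1,J_1)\le\omega^{-3}\psi'(I_1,J_1)$. So, whenever $\Psi(I_1,J_1)\ge\omega m$,
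$$P(F)\ge\tfrac12\omega^7n^{-c/10}m\ge mn^{-c/2}.$$

The set $F$ is determined by $I,J,I_1,J_1$, for which there are at most $16^m$ choices. By Lemma 2.2, with probability $1-e^{-m}$ every such $F$ contains a pivot whenever $\det\mathbf H^{I_1,J_1}\ne0$. Starting from $(I,J)$, use these pivots until $\Psi<\omega m$. This takes at least $(\Psi(I,J)-\omega m)/(1+\omega)\ge|I|-k_0$ steps. ∎

*Proof of Theorem 4.1.* Assume the conclusions of Lemma 4.4, for all $k\le k_0$, and of Lemma 4.5. Put
$$D=\max_{0\le r\le k_0}\sum_{i\le m-r}\ln s_i(\mathbf H),\qquad\Lambda=\sum_{i\le Kk_0}\ln_+s_i(\mathbf H).$$
Since $\ln R_k\le12L+\ln_+s_{Kk}(\mathbf H)$, Lemma 4.4 gives
$$\ln|\det\mathbf H|\ge D-12k_0L^7-L^{-5}\Lambda.$$
Every minor of order at least $m-k_0$ has modulus at most $e^D$. So by Lemma 4.5,
$$|\det\mathbf H^{I,J}|\le(2n)^{|I|}e^D\quad\text{for all matchable }(I,J). \tag{4.4}$$
By the Cauchy–Binet formula, some minor of order $r\le Kk_0$ has modulus at least $n^{-r}e^\Lambda$. Lemma 3.4(a) and (4.4) give $0\le\Lambda\le D+3mL$. Consequently
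$$\ln|\det\mathbf H|\ge(1-L^{-4})D-m/(2L)\ge-4mL.$$
Finally, expand $\det(\mathbf H+n^{-4}\boldsymbol\Xi)$ in the entries of $\boldsymbol\Xi$. By Lemma 3.4(b) and (4.4), its modulus is at most $(1+2n^{-3})^me^D\le e^{D+1}$. ∎

## 5. The regularized determinant

We return to $\mathbf M=\mathbf A+\mathbf Y-z\mathbf I$. Take the sets $I_g,J_g$ of Proposition 3.2 and their matchings from Lemma 3.4(b). Let $\pi$ be the involution which exchanges the two ends of each matching edge. It is defined on all but $n^{1-c/200}$ indices. Let $\boldsymbol\Xi$ have independent entries, uniform on the unit circle, in the positions $(j,\pi j)$, and zeros elsewhere.

Let $V$ be obtained from $\{1,\dots,n\}$ by removing some of the sets $I_g\cup J_g$, of total size at most $n/L$. Let $Q$ be the set of unmatched indices in $V$.

**Theorem 5.1.** *Fix $z\ne0$ and $0<\tau<1$. With probability at least $1-e^{-n}$, the inequalities*
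$$\ln|\det\mathbf M_Q|\ge-n/L^2,\qquad\ln\det(\tau^2\mathbf I+\mathbf M\mathbf M^*)\le2n\big(U(z)+\Delta(\tau,z)\big) \tag{5.1}$$
*imply*
$$\mathbf E_\Xi\ln|\det(\mathbf M+n^{-4}\boldsymbol\Xi)_V|\ge n\big(U(z)-C\Delta(\tau,z)-o(1)\big).$$
*Here $C$ depends only on $\theta$, and $o(1)$ is uniform in $V$ and on $\Omega_n$.*

*Proof.* **Step 1: weighted sums of minors.** For $Q\subset W\subset V$ and real vectors $a,b$, put
$$\Phi_W(a,b)=\ln\sum_{I,J\subset W\setminus Q,\ |I|=|J|}e^{a(I)+b(J)}\,|\det\mathbf M_W^{I,J}|^2 ,$$
where $a(I)=\sum_Ia_j$. This is a convex function of $(a,b)$. Let $\mathbf N$ be the Schur complement of $\mathbf M_Q$ in $\mathbf M_W$, and put $\tilde N_{jk}=e^{-(a_j+b_k)/2}N_{jk}$. The Cauchy–Binet formula gives
$$\Phi_W(a,b)=2\ln|\det\mathbf M_Q|+\sum_{W\setminus Q}(a_j+b_j)+\ln\det(\mathbf I+\tilde{\mathbf N}\tilde{\mathbf N}^*). \tag{5.2}$$

By Jensen's formula, applied to one entry of $\boldsymbol\Xi$ at a time, the expectation in the theorem is at least $\ln(n^{-4|I|}|\det\mathbf M_V^{I,\pi I}|)$ for every $I\subset V\setminus Q$. Also $\sum_In^{-|I|}\le e$. Lemma A.1 with $w=n^{-9}$, applied to $(N_{j,\pi k})$, therefore gives
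$$2\mathbf E_\Xi\ln|\det(\mathbf M+n^{-4}\boldsymbol\Xi)_V|\ge\inf\Phi_V(a,b)-2,$$
where the infimum is over all $a,b$ with
$$a_j+b_{\pi j}=-10L\qquad(j\in V\setminus Q). \tag{5.3}$$

We reduce this infimum to a finite set. Under (5.3), $\tilde N_{j,\pi k}=n^5e^{(a_k-a_j)/2}N_{j,\pi k}$, and (5.1) gives $\|\mathbf N\|\le e^n$. Order the numbers $a_j$ and shrink every gap longer than $n^2$ to length $n^2$. The entries damped across such a gap are at most $e^{-n}$ both before and after shrinking, so replacing them by zero changes (5.2) by at most one. After this replacement, the modulus of each minor of $\tilde{\mathbf N}$ is nondecreasing in the lengths of these gaps. Thus shrinking increases $\Phi_V$ by at most two. Translating $a$ changes nothing, and rounding it to multiples of $1/n$ changes $\Phi_V$ by at most two.

Hence it suffices to treat a deterministic family of at most $n^{5n}$ pairs satisfying (5.3). Fix one such pair. All exceptional events below will have probability at most $e^{-nL^2}$.

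**Step 2: steep pairs.** Call $(j,k)\in(V\setminus Q)^2$ *steep* if $a_j+b_k<-3000L$. Let $\psi$ be a fractional matching of rows to columns along steep pairs, with $\psi_{jk}\le L^2S^\circ_{jk}$ and maximal total weight $h$. By the max-flow min-cut theorem, some set of at most $h$ indices meets all steep pairs except for pairs of total $S^\circ$-weight at most $n/L^2$.

If $h\ge n/L^2$, we add to this set a random sample, taking $j\in V\setminus Q$ with probability
$$d_j=\min\{1,\ L^{-2}+\psi(j,V)+\psi(V,j)\}.$$
Some outcome has at most $4h$ elements, and on it the weights $\psi_{jk}/(d_jd_k)$ have total at least $0.9h$ and row and column sums at most two. Fix this outcome.

In either case let $Z$ be the closure of the resulting set under $\pi$, and put $W=V\setminus Z$. Then $|Z|\le10h$. We claim that
$$\Phi_V(a,b)\ge\Phi_W(a,b)+L|Z|-o(n). \tag{5.4}$$
By (5.3), each term of $\Phi_W$, multiplied by $e^{-10L|Z|}$, is a term of $\Phi_V$. This proves (5.4) if $h<n/L^2$.

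Otherwise, after removal of any $h/20$ rows and $h/20$ columns, the steep pairs in $Z\times Z$ still have $S^\circ$-weight at least $n/L^9$. By (2.1), Lemma 2.2 and a union bound over the at most $4^n$ minors, we can perform $\lfloor h/20\rfloor$ successive steep pivots inside $Z\times Z$, starting from every nonzero term. Each pivot multiplies the term by at least $n^{2997}$, and distinct terms remain distinct. This gives (5.4).

**Step 3: concentration.** Put $t=\theta/9000$ and
$$a_j'=ta_j+(1-t)\ln\tau,\qquad b_j'=tb_j+(1-t)\ln\tau,\qquad w=\tau^2n^{-\theta/3}.$$
Call $(j,k)\in(W\setminus Q)^2$ *free* if it is not steep and $S_{jk}^\circ>0$. Write $\mathbf M_W=\mathbf D-z\mathbf I+\mathbf Y'$, where $\mathbf Y'$ consists of the free entries of $\mathbf Y$. The other entries of $\mathbf Y_W$ have total variance $O(n/L^2)$. By Bernstein's inequality and the definition of $\Omega_n$, outside an exceptional event $\|\mathbf D\|_2^2=o(n/L)$. Condition on $\mathbf D$, which determines $\mathbf M_Q$, and let $\mathbf E'$ denote expectation over $\mathbf Y'$.

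For free pairs $e^{a'_j+b'_k}\ge w$. So in (5.2) for $(a',b')$, the random parts of the entries of $\tilde{\mathbf N}$ are independent and bounded by $r=n^{-\theta/6}/\tau$. The function $\ln(1+x^2)$ is a difference of two even convex Lipschitz functions. Hence, as in [8], $\Phi_W$ is a difference of two convex functions of $\tilde{\mathbf N}$ with Lipschitz constant $C\sqrt n$ in the Frobenius norm. Talagrand's inequality [19] bounds the probability of a deviation $u$ from the mean by $C\exp(-u^2/(Cnr^2))$. It follows that, outside an exceptional event,
$$\Phi_W(a',b')\ge\ln\mathbf E'e^{\Phi_W(a',b')}-n/L. \tag{5.5}$$

**Step 4: the expectation.** Let $\boldsymbol\Sigma$ be the variance matrix of $\mathbf Y'$. Distinct monomials in the free entries are orthogonal. Keeping only principal minors, we obtain
$$\mathbf E'e^{\Phi_W(a',b')}\ge\sum_{T,I}\operatorname{per}\boldsymbol\Sigma_T\;e^{a'(I)+b'(I)}\,|\det(\mathbf D-z\mathbf I)_{W\setminus(T\cup I)}|^2,$$
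where $T$ and $I$ are disjoint subsets of $W\setminus Q$.

Let $Z^-$ be the set of $j\in W\setminus Q$ for which $(j,j)$ is steep. Put $Z^+=\pi Z^-$ and $W_0=W\setminus(Q\cup Z^-\cup Z^+)$. By (5.3), the numbers $a_j+b_j$ at $j$ and at $\pi j$ add up to $-20L$. So $Z^+$ and $Z^-$ are disjoint, and for every $I\supset Z^+$,
$$e^{a'(I)+b'(I)}\ge n^{\theta|Z^+|/4}\,w^{|I\setminus Z^+|}.$$
Restrict the sum to $T\subset W_0$ and $I\supset Z^+$, and apply Lemma A.2 on the index set $W\setminus(T\cup Z^+)$. With $q=|z|^2$ we get
$$\ln\mathbf E'e^{\Phi_W(a',b')}\ge\ln\operatorname{per}(q\mathbf I+\boldsymbol\Sigma_{W_0})+\tfrac\theta5L|Z^+|-o(n). \tag{5.6}$$

If $q\ge1$, the permanent is at least $q^{|W_0|}=e^{2|W_0|U(z)}$. If $q<1$, we use the inequality of Gurvits [9]: for a nonnegative matrix $\mathbf C$ and a doubly stochastic matrix $(f_{jk})$,
$$\ln\operatorname{per}\mathbf C\ge\sum_{j,k}\Big(f_{jk}\ln\frac{C_{jk}}{f_{jk}}+(1-f_{jk})\ln(1-f_{jk})\Big).$$
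For $j\ne k$ in $W_0$, take $f_{jk}=(1-q)S_{jk}$ if both $(j,k)$ and $(k,j)$ are free, and $f_{jk}=0$ otherwise. Put $x_j=\sum_{k\ne j}f_{jk}$ and $f_{jj}=1-x_j$. This matrix is doubly stochastic because $\mathbf S$ is symmetric. Row $j$ contributes at least
$$-x_j\ln(1-q)-x_j+(1-x_j)\ln\frac q{1-x_j}+x_j\ln x_j-o(1).$$
Apart from the $o(1)$, this is a continuous function of $x_j\in[0,1-q]$, with value $q-1=2U(z)$ at $x_j=1-q$. Both $n-|W_0|$ and $\sum_j(1-q-x_j)$ are at most $C(|Z|+|Z^+|)+o(n)$. Thus in both cases
$$\ln\operatorname{per}(q\mathbf I+\boldsymbol\Sigma_{W_0})\ge2nU(z)-o(n)-o(L)(|Z|+|Z^+|).$$
Together with (5.5) and (5.6), this gives
$$\Phi_W(a',b')\ge2nU(z)-o(n)-o(L)|Z|. \tag{5.7}$$

**Step 5: convexity.** Let $\Phi_0$ be the value of $\Phi_W$ at $a_j=b_j=\ln\tau$. Expanding $\det(\tau^2\mathbf I+\mathbf M\mathbf M^*)$ in squared minors and using (5.1), we get
$$\Phi_0\le2n\big(U(z)+\Delta(\tau,z)\big)+2(n-|W|)\ln(1/\tau).$$
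By convexity, $\Phi_W(a',b')\le t\Phi_W(a,b)+(1-t)\Phi_0$. Since $t$ is a constant, (5.7) yields
$$\Phi_W(a,b)\ge2nU(z)-2n\Delta(\tau,z)/t-o(n)-o(L)|Z|.$$
The last term is absorbed by the gain in (5.4). A union bound over the family from Step 1 finishes the proof. ∎

## 6. Proof of the main theorem

Let $z$ be uniformly distributed on a fixed disc, independently of everything else. The logarithm is locally square integrable in the plane. So every matrix $\mathbf C$ of order at most $n$ and norm at most $2n$ satisfies
$$\mathbf E_z\big(\ln_-|\det(\mathbf C-z\mathbf I)|\big)^2\le Cn^2,\qquad\mathbf E_z\ln^2|\det(\mathbf C-z\mathbf I)|\le Cn^2L^2. \tag{6.1}$$
All expectations below are conditional on $\Omega_n$.

Put $\kappa=L^{-4}$. Independently for each $g$, declare the pair $(I_g,J_g)$ *regularized* with probability $(1-\kappa)^2$, and *deleted* otherwise. Regularizing means adding $n^{-4}\boldsymbol\Xi$ on the blocks $I_g\times J_g$ and $J_g\times I_g$. Deleting means removing the rows and columns $I_g\cup J_g$. Let $\mathbf M^{(g)}$ be obtained from $\mathbf M$ by carrying out these operations for the first $g$ pairs. We claim that
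$$\mathbf E\big(\ln|\det\mathbf M^{(g-1)}|\,\big|\,\mathcal F\big)\ge\mathbf E\big(\ln|\det\mathbf M^{(g)}|\,\big|\,\mathcal F\big)-3m_g/L-n^{-3}. \tag{6.2}$$

Consider the two blocks of pair $g$ in $\mathbf M^{(g-1)}$ separately. Each may be left exact ($e$), regularized ($r$), or have its rows and columns removed ($d$). Let $f(x,y)$ be the logarithm of the modulus of the determinant when the two blocks are in states $x$ and $y$. The matrix in state $(d,d)$ is a principal submatrix, so it is invertible for almost every $z$.

By (2.1) and Proposition 3.2, both blocks of $\mathbf Y$ satisfy the assumptions of Section 4. Apply Theorem 4.1 to the Schur complement onto one block, conditionally on all other entries. Outside an event of probability $4n^{-10}$ we obtain
$$f(d,e)\ge f(d,d)-4m_gL,\qquad f(r,d)\ge f(d,d)-4m_gL,$$
$$f(e,e)\ge(1-\kappa)f(r,e)+\kappa f(d,e)-m_g/L,$$
$$f(r,e)\ge(1-\kappa)f(r,r)+\kappa f(r,d)-m_g/L.$$
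The first two inequalities ensure that the Schur complements used in the last two exist. Combining all four gives
$$f(e,e)\ge(1-\kappa)^2f(r,r)+\big(1-(1-\kappa)^2\big)f(d,d)-3m_g/L.$$
By (6.1), the exceptional event contributes at most $n^{-3}$ to the expectations. This proves (6.2).

Summing over $g$ yields
$$\mathbf E\ln|\det\mathbf M|\ge\mathbf E\ln|\det(\mathbf M+n^{-4}\boldsymbol\Xi)_V|-o(n), \tag{6.3}$$
where $V$ is the set of undeleted indices.

The hypotheses of Theorem 5.1 hold with probability $1-o(1)$. Indeed, $\mathbf E(n-|V|)\le2\kappa n$. The first inequality in (5.1) follows from $\mathbf E_z\ln_-|\det\mathbf M_Q|\le C|Q|$, and the second from Lemma 2.1. Since $\tau$ is arbitrary, the negative part of
$$\tfrac1n\mathbf E_\Xi\ln|\det(\mathbf M+n^{-4}\boldsymbol\Xi)_V|-U(z)$$
tends to zero in probability. By (6.1) it also tends to zero in mean.

Put $u_n(z)=\frac1n\ln|\det(\mathbf X-z\mathbf I)|$. Then (6.3) gives $\mathbf E(u_n-U)\ge-o(1)$. On the other hand, Lemma 2.1 shows that $(u_n-U)_+\to0$ in probability. This convergence also holds in mean, because $u_n\le\frac12\ln(\|\mathbf M\|_2^2/n)$. Therefore $\mathbf E|u_n-U|\to0$.

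The disc was arbitrary and $\Pr(\Omega_n)\to1$. So for every smooth compactly supported $\phi$, the eigenvalues $\zeta_j$ of $\mathbf X$ satisfy
$$\frac1n\sum_j\phi(\zeta_j)=\frac1{2\pi}\int u_n\nabla^2\phi\longrightarrow\frac1{2\pi}\int U\nabla^2\phi=\int\phi\,d\mu$$
in probability. This proves Theorem 1.2, and with it Theorem 1.1. ∎

## Appendix

**Lemma A.1.** *For a square matrix $\mathbf N$ of order at most $n$ and $w>0$,*
$$\sum_Iw^{|I|}|\det\mathbf N^{I,I}|^2\ge e^{-1}\inf_{t_j>0}\ \sum_{|I|=|J|}\Big(\frac wn\Big)^{|I|}\frac{\prod_It_j}{\prod_Jt_j}\,|\det\mathbf N^{I,J}|^2 .$$

*Proof.* A polynomial is *stable* if it is identically zero or has no zero with all variables in the open upper half-plane. We use three standard facts [23].

- The polynomial $\det(\sum x_i\mathbf C_i)$ is stable when the $\mathbf C_i$ are positive semidefinite.
- Stability is preserved by derivatives in nonnegative directions and by real specialization of variables.
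- If $c_0+c_1x+c_2y+c_3xy$ is real and stable, then $c_0c_3\le c_1c_2$.

Thus
$$F(x,y)=\det\big(\operatorname{diag}(x)+\mathbf N\operatorname{diag}(y)\mathbf N^*\big)=\sum_{|I|=|J|}|\det\mathbf N^{I,J}|^2\prod_{j\in I}x_j\prod_{j\notin J}y_j$$
is stable and multi-affine, with nonnegative coefficients. The sum on the right side of the lemma is $F(wt/n,t)/\prod t_j$.

Write $F=c_0+c_1x_1+c_2y_1+c_3x_1y_1$, with the other variables positive. Then
$$\inf_{t_1>0}\frac{F|_{x_1=wt_1/n,\;y_1=t_1}}{t_1}\le\big(\sqrt{wc_1/n}+\sqrt{c_2}\big)^2\le(1+1/n)(wc_1+c_2).$$
The polynomial $wc_1+c_2=(w\partial_{x_1}+\partial_{y_1})F|_{x_1=y_1=0}$ is again stable. Repeating this for every index leaves exactly the terms with $I=J$. ∎

**Lemma A.2.** *Fix $z\ne0$ and let $1/n\le w=o(1)$. Let $\mathbf D$ be indexed by a set $G$ with $|G|\le n$, and let $Q\subset G$. Suppose that $\|\mathbf D\|_2^2=o(n/L)$, $|Q|\le n/L^3$ and $|\det(\mathbf D-z\mathbf I)_Q|\ge e^{-n/L^2}$. Then*
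$$\sum_{I\subset G\setminus Q}w^{|I|}\,|\det(\mathbf D-z\mathbf I)_{G\setminus I}|^2\ge|z|^{2|G|}e^{-o(n)}.$$

*Proof.* The Schur complement of the block $Q$ in $\mathbf D-z\mathbf I$ is $\mathbf D'-z\mathbf I$, where $\mathbf D'=\mathbf D_{G\setminus Q}+\mathbf C$ and $\operatorname{rank}\mathbf C\le|Q|$. By Horn's inequality, every product $s_1(\mathbf C)\cdots s_r(\mathbf C)$ is at most $n^{3|Q|}e^{n/L^2}$.

Fix $0<\epsilon<|z|/8$. Since $s_{2i-1}(\mathbf D')\le s_i(\mathbf D)+s_i(\mathbf C)$, we have
$$\sum_i\ln_+\frac{s_i(\mathbf D')}{2\epsilon}=o(n/L).$$
By Weyl's product inequality, only $o(n/L)$ eigenvalues $\zeta_i$ of $\mathbf D'$ have modulus greater than $4\epsilon$. So the mean of $\ln|\det(\mathbf D'-(z-u)\mathbf I)|$ over the circle $|u|=w$ equals
$$\sum_i\ln\max\{w,|\zeta_i-z|\}\ge|G|\ln(|z|-4\epsilon)-o(n).$$
On this circle, expansion in $u$ and the Cauchy–Schwarz inequality give
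$$|\det(\mathbf D'-(z-u)\mathbf I)|^2\le(1+w)^n\sum_Iw^{|I|}|\det(\mathbf D'-z\mathbf I)^{I,I}|^2 .$$
Multiply by $|\det(\mathbf D-z\mathbf I)_Q|^2$ and let $\epsilon\to0$. ∎
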